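\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{mdef}[mthm]{Definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bF}{\mathbb F}
\newcommand{\bM}{\mathbb M}
\newcommand{\bR}{\mathbf R}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
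\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{E}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Local and flexible stability of property (T) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fournier-Facio, Gerasimova and Spaas proved that an infinite hyperlinear group with property (T) is not locally Hilbert--Schmidt stable, and likewise for sofic groups and permutations. We show that this obstruction survives any prescribed sublinear increase of the dimension, and that this is optimal: for $n\geq 8$, the group $\SL_n(\Z)$ is flexibly Hilbert--Schmidt stable and flexibly permutation stable. The same holds for the Steinberg group $\St_n(R)$ of every finitely presented ring, and the local versions hold for every countable ring. We deduce that $\SL_\infty(\Z)$ is locally stable with no increase of the dimension, and that for $n\geq 8$ the elementary group $\EL_n(R)$ is hyperlinear if and only if $R$ is locally embeddable into finite rings.
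\end{abstract}

\maketitle

\section{Introduction}

A group is stable if approximate solutions of its relations can be corrected to exact ones. The two most studied settings are unitary matrices with the normalized Hilbert--Schmidt norm (\emph{HS-stability}, see \cite{HS}) and permutations with the normalized Hamming distance (\emph{P-stability}, see \cite{GR}). Local stability only asks to correct finitely many relations at a time. It was defined for permutations by Bradford \cite{Bra}, and for unitaries by Fournier-Facio, Gerasimova and Spaas \cite{FGS}. For amenable groups, (local) HS-stability is governed by characters \cite{HS,FGS}, which has led to many examples and non-examples \cite{DLV,Eck}.

For infinite hyperlinear groups with property (T), the known results are negative. Becker and Lubotzky \cite{BL} showed that these groups are not HS-stable, by deleting one dimension from a large irreducible representation. By \cite[Theorem~G]{FGS}, they are not even locally HS-stable. Both results have analogues for sofic groups and permutations. Since the deleted dimension can be put back, Becker and Lubotzky proposed \emph{flexible} stability as a possible remedy. Some property (T) groups fail this weaker property as well \cite{ISW}. For $\SL_n(\Z)$ and other higher rank lattices, flexible stability has appeared as an unproved hypothesis with strong consequences \cite{BB,Dog,DV}. We refer to \cite{FW} for recent work on related lifting properties.

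The goal of this paper is to determine how far the obstruction of \cite{BL,FGS} reaches. We keep track of the number of added dimensions as follows.

\begin{mdef}\label{def}
A sequence of maps $\vphi_k:\Gamma\to\U(d_k)$ is an \emph{approximate homomorphism} if $\norm{\vphi_k(gh)-\vphi_k(g)\vphi_k(h)}_2\to0$ for all $g,h\in\Gamma$. It is a \emph{partial homomorphism} if, for all $g,h$, this quantity vanishes for large $k$. It is \emph{close} to $\psi_k:\Gamma\to\U(d_k')$, where $d_k'\geq d_k$, if $\norm{\vphi_k(g)-P\psi_k(g)P}_2\to0$ for all $g$. Here $P$ is the projection onto $\C^{d_k}$. If moreover $d_k'/d_k\to1$, we say \emph{flexibly close}.

Let $f:\N\to[0,\infty)$. The group $\Gamma$ is \emph{HS-stable with padding $f$} if every approximate homomorphism is close to a sequence of homomorphisms with $d_k'\leq d_k+f(d_k)$. It is \emph{HS-stable} if this holds for $f=0$, and \emph{flexibly HS-stable} if we require $d_k'/d_k\to1$ instead. We add the word \emph{locally} if $(\psi_k)$ only has to be a partial homomorphism. The versions for \emph{P-stability} are obtained by requiring all $\vphi_k(g)$ and $\psi_k(g)$ to be permutation matrices.
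\end{mdef}

Our first result strengthens \cite[Theorem~G]{FGS}, which corresponds to $f=0$.

\begin{mthm}[Section~\ref{sec:negative}]\label{thm:negative}
Let $\Gamma$ have property (T), and suppose that $f(d)/d\to0$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is HS-stable.
\item $\Gamma$ is locally HS-stable with padding $f$.
\item Every hyperlinear quotient of $\Gamma$ is finite.
\end{enumerate}
The same holds for P-stability, with sofic quotients in (3).
\end{mthm}

The proof is a refinement of the arguments in \cite{BL,FGS}. One would like to remove $f$ from the statement, and conclude that an infinite hyperlinear group with property (T) is never flexibly locally stable. Our main result shows that this is false.

\begin{mthm}[Sections~\ref{sec:main} and \ref{sec:local}]\label{thm:main}
Let $n\geq8$.
\begin{enumerate}
\item $\SL_n(\Z)$ is flexibly HS-stable and flexibly P-stable.
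\item For every finitely presented ring $R$, the Steinberg group $\St_n(R)$ is flexibly HS-stable and flexibly P-stable.
\item For every countable ring $R$, the group $\St_n(R)$ is flexibly locally HS-stable and flexibly locally P-stable.
\end{enumerate}
\end{mthm}

In particular, Theorem~\ref{thm:negative} fails for $f(d)=\eps d$, however small $\eps>0$ is. To our knowledge, no infinite hyperlinear (respectively sofic) group with property (T) was previously known to be flexibly HS-stable (respectively P-stable), even locally. Becker and Chapman \cite{BC} proved \emph{uniform} flexible P-stability of $\SL_n(\Z)$. There the defect is assumed to be small on all pairs of group elements at once, whereas here it is only controlled on finitely many relations.

Next, the hypothesis that $\Gamma$ has property (T) in \cite[Theorem~G]{FGS} cannot be relaxed to $\Gamma$ containing an infinite property (T) subgroup, or even being a directed union of such subgroups.

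\begin{mthm}[Section~\ref{sec:local}]\label{thm:infty}
The group $\SL_\infty(\Z)=\bigcup_n\SL_n(\Z)$ is locally HS-stable and locally P-stable. So is $\St_\infty(R)$, for every countable ring $R$.
\end{mthm}

Finally, we record some consequences for approximation properties. As for groups, a ring is \emph{LEF} if each finite subset admits an injection into a finite ring preserving the unit and those sums and products that stay in the subset.

\begin{mcor}[Section~\ref{sec:local}]\label{cor}
Let $n\geq8$.
\begin{enumerate}
\item For a countable ring $R$, the group $\EL_n(R)$ is hyperlinear if and only if it is sofic, if and only if it is LEF, if and only if $R$ is LEF.
\item There is an LEF group with property (T) which is flexibly locally HS-stable and flexibly locally P-stable, but neither flexibly HS-stable nor flexibly P-stable.
\item For every prime $p\geq5$, the finite central extension $\St_n(\Z[1/p])$ of $\SL_n(\Z[1/p])$ is not hyperlinear.
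\end{enumerate}
\end{mcor}

Part (3) is an unconditional counterpart of conditional results of Dogon \cite{Dog} and Dogon--Vigdorovich \cite{DV} on central extensions of lattices.

The proof of Theorem~\ref{thm:main} recovers a finite quotient of $R$ from an approximate representation. Its essential external input is a recent preprint of Alekseev, Liu and Thom \cite{ALT}, according to which the commutant of a property (T) group in a matrix ultraproduct is an ultraproduct of subalgebras. This is a matrix analogue of results of Kun \cite{Kun} and Alekseev--Thom \cite{AT}. We use it to place a row $R^4\leq\St_n(R)$ in an ultraproduct $A$ of abelian algebras normalized by $\St_4(R)$. The main new step, Proposition~\ref{prop:test}, shows that equivariant homomorphisms $R^4\to\U(A)$ can be tested by finitely many equations, and are uniformly separated when the action is ergodic. They therefore form an ultraproduct of finite $R$-modules. The idea of extracting finite algebraic structures from separated clusters of approximate solutions comes from the work of Kun and Thom \cite{KT} on almost automorphisms of expanders.

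The argument uses $1+3+4$ distinct indices, which explains the bound $n\geq8$. We do not settle the cases $3\leq n\leq7$, and we obtain no rate of stability.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} states the results we quote and gives a reduction to irreducible approximate representations. Theorem~\ref{thm:negative} is proved in Section~\ref{sec:negative}. Section~\ref{sec:abelian} treats equivariant homomorphisms into abelian algebras. In Section~\ref{sec:main} we prove the first two parts of Theorem~\ref{thm:main}. The remaining statements are deduced in Section~\ref{sec:local}.

\section{Preliminaries}\label{sec:prelim}

Rings are associative and unital, not necessarily commutative, and ideals are two-sided. Finite generation and finite presentation of rings are understood over $\Z$. We write $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Ultraproducts}
Fix an arbitrary non-principal ultrafilter $\omega$ on $\N$. Throughout, $(M,\tau)$ is a tracial ultraproduct $\prod_\omega\bM_{d_k}$. In statements about $M$, limits are taken along $\omega$, and ``for most $k$'' means for a set of $k$ belonging to $\omega$. An approximate homomorphism induces a homomorphism $\pi:\Gamma\to\U(M)$. Conversely, every such $\pi$ is induced by maps $\vphi_k:\Gamma\to\U(d_k)$. We call $\pi$ \emph{irreducible} if $\pi(\Gamma)'\cap M=\C$.

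If $d'_k\geq d_k$ and $d'_k/d_k\to1$, the corner inclusions identify $M$ with $\prod_\omega\bM_{d'_k}$. The words ``after padding'' refer to this identification. We will often use that an identity which holds in $M$ for \emph{all} sequences of parameters holds uniformly in the parameter, up to an error tending to $0$. To see this, choose the worst parameter for each $k$.

\subsection{Uniform stability of finite groups}

\begin{theorem}[{\cite{GH,DOT} for (1), \cite{BC} for (2)}]\label{thm:uniform}
There are absolute constants $C,\eps_0>0$ such that the following holds for every finite group $G$ and every $\eps\leq\eps_0$.
\begin{enumerate}
\item Suppose that $F:G\to\U(d)$ satisfies $\norm{F(gh)-F(g)F(h)}_2\leq\eps$ for all $g,h$. Then there is a homomorphism $\psi:G\to\U(d')$ with $d\leq d'\leq(1+C\eps^2)d$ and $\norm{F(g)-P\psi(g)P}_2\leq C\eps$ for all $g$.
\item If $F$ takes values in permutation matrices, then $\psi$ can be chosen to do so too.
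\end{enumerate}
\end{theorem}

\subsection{Property (T) and commutants}
Let $\Lambda$ have property (T), with finite generating set $S$. There is $C_\Lambda$ such that for every unitary representation $\mathcal H$ and every $\xi\in\mathcal H$,
\begin{equation}\label{eq:T}
\operatorname{dist}(\xi,\mathcal H^\Lambda)^2\leq C_\Lambda\sum_{s\in S}\norm{s\xi-\xi}^2,
\end{equation}
see \cite{BHV}. In particular, a vector that is almost fixed by $S$ is uniformly almost fixed by $\Lambda$. It follows that a group which is a product $\Lambda_1\cdots\Lambda_r$ of subgroups with property (T) has property (T).

\begin{theorem}[{\cite[Theorem~B]{ALT}}]\label{thm:ALT}
Let $\Lambda$ have property (T) and let $\pi:\Lambda\to\U(M)$ be a homomorphism. Then $\pi(\Lambda)'\cap M=\prod_\omega B_k$ for some unital $*$-subalgebras $B_k\subseteq\bM_{d_k}$.
\end{theorem}

By a \emph{cost} we mean a bounded function $\Delta\geq0$, defined on all maps $\Lambda\to\U(d)$ for all $d$ and invariant under unitary conjugation, with two properties. First, $\Delta(\bigoplus_i\vphi_i)$ is at most the average of the $\Delta(\vphi_i)$, weighted by dimension. Second, if $(\vphi_k)$ induces a homomorphism $\pi$, then whether $\Delta(\vphi_k)\to0$ depends only on $\pi$. When it does tend to $0$, we write $\Delta(\pi)=0$.

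\begin{lemma}\label{lem:reduction}
Let $\Lambda$ have property (T) and let $\Delta$ be a cost. If $\Delta(\pi)=0$ for all irreducible homomorphisms $\pi$ into matrix ultraproducts, then $\Delta(\pi)=0$ for all homomorphisms $\pi$ into matrix ultraproducts.
\end{lemma}

\begin{proof}
For finite $L\subseteq\Lambda$ and $\eps>0$, call $\vphi:\Lambda\to\U(d)$ \emph{good} if $\norm{\vphi(gh)-\vphi(g)\vphi(h)}_2\leq\eps$ for $g,h\in L$, and every contraction $x\in\bM_d$ of trace zero satisfies
\begin{equation}\label{eq:good}
\norm{x}_2^2\leq C_\Lambda\sum_{s\in S}\norm{x\vphi(s)-\vphi(s)x}_2^2+\eps.
\end{equation}
A sequence of good maps with $L\uparrow\Lambda$ and $\eps\to0$ induces an irreducible homomorphism. So, given $\eta>0$, we can fix $L,\eps$ such that every good map has cost at most $\eta$.

Let $\pi$ be arbitrary and take $B_k$ from Theorem~\ref{thm:ALT}. Choose minimal projections $p_{k,i}$ of $B_k$ with sum $1$. The map $x\mapsto\sum_ip_{k,i}xp_{k,i}$ is an average of conjugations by unitaries of $B_k$, so the map it induces on $M$ fixes $\pi(\Lambda)$. Hence $\pi$ is induced by block diagonal unitary maps $\vphi_k=\bigoplus_i\vphi_{k,i}$.

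By Markov's inequality, the total trace of the blocks violating the first condition tends to $0$. In each block violating \eqref{eq:good}, choose a witness, and let $x_k$ be the sum of these. It is a contraction, and it is orthogonal to $B_k$ because $p_{k,i}B_kp_{k,i}=\C p_{k,i}$. Applying \eqref{eq:T} to $(x_k)\in L^2(M)$ shows that the total trace of these blocks also tends to $0$. Thus $\lim\Delta(\vphi_k)\leq\eta$.
\end{proof}

\subsection{Steinberg groups}
For $n\geq3$, the group $\St_n(R)$ has generators $x_{ij}(r)$, where $r\in R$ and $1\leq i\neq j\leq n$, and relations
\begin{align}
x_{ij}(r)x_{ij}(s)&=x_{ij}(r+s),\label{St1}\\
[x_{ij}(r),x_{pq}(s)]&=1&&(p\neq j,\ q\neq i),\label{St2}\\
[x_{ij}(r),x_{jl}(s)]&=x_{il}(rs)&&(i,j,l\text{ distinct}).\label{St3}
\end{align}
It is perfect, and it maps onto the group $\EL_n(R)$ generated by the elementary matrices. The kernel is denoted by $K_2(n,R)$.

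For a set of indices $J$, let $H_J$ be the subgroup generated by the $x_{pq}(r)$ with $p,q\in J$. It acts from the right on the module $R^J$ of row vectors, whose standard basis is $(e_j)$. For $i\notin J$ and $v\in R^J$, put $x_{iJ}(v)=\prod_{j\in J}x_{ij}(v_j)$. Then $h^{-1}x_{iJ}(v)h=x_{iJ}(vh)$ for $h\in H_J$.

\begin{theorem}[\cite{EJ}]\label{thm:EJ}
If $R$ is finitely generated and $m\geq3$, then $\St_m(R)$ and $R^m\rtimes\St_m(R)$ have property (T). Here $R^m$ may consist of rows or of columns.
\end{theorem}

The second assertion follows from the first and relative property (T) for $R^2$ under elementary transformations. The latter goes back to \cite{Sh99,Kas}; see \cite[Appendix~A]{EJ} for the form needed for Steinberg groups.

We also need the following classical facts. A ring has \emph{stable rank one} if $Ra+Rb=R$ implies that $a+cb$ is left invertible for some $c$. This first-order condition holds for finite rings \cite{Bas}, and thus for their ultraproducts.

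\begin{theorem}\label{thm:K}
Let $n\geq5$.
\begin{enumerate}
\item \textup{(Kervaire, Steinberg; see \cite[\S5]{Mil})} For every ring $R$, every central extension of $\St_n(R)$ splits.
\item \textup{(\cite{Bas,Vas,vdK})} If $R$ has stable rank one, then $[\GL_n(R),\GL_n(R)]=\EL_n(R)$. Moreover, $K_2(n,R)$ maps isomorphically to $K_2(R)$, and it is central in $\St_n(R)$.
\item \textup{(\cite{NS})} In a finite group generated by $r$ elements, every element of the derived subgroup is a product of a number of commutators bounded in terms of $r$.
\end{enumerate}
\end{theorem}

\section{Failure of local stability with sublinear padding}\label{sec:negative}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
The implication $(1)\Rightarrow(2)$ is clear.

$(3)\Rightarrow(1)$. Residually hyperlinear groups are hyperlinear, so $\Gamma$ has a largest hyperlinear quotient, which is finite by assumption. Every homomorphism $\Gamma\to\U(M)$ factors through it, and finite groups are HS-stable \cite{HS}. The sofic case is the same, using \cite{GR}.

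$(2)\Rightarrow(3)$. By Shalom's theorem \cite{Sh00}, we have $\Gamma=\Gamma_0/N$ with $\Gamma_0$ finitely presented and with property (T). Call a sequence of representations of $\Gamma_0$ \emph{admissible} if each element of $N$ lies in all but finitely many of their kernels. Admissible sequences give partial homomorphisms of $\Gamma$. Conversely, every partial homomorphism agrees eventually, at each element, with an admissible sequence \cite[Lemma~2.22]{FGS}.

Suppose that $\Gamma$ has an infinite hyperlinear quotient $Q$. Apply (2) to a hyperlinear approximation of $Q$ with dimensions tending to infinity. We get an admissible sequence $(\psi_k)$ with $\norm{\psi_k(g)-\psi_k(h)}_2\to\sqrt2$ whenever $g$ and $h$ differ in $Q$. The irreducible constituents of the $\psi_k$ have unbounded dimension. Otherwise they would come from a finite list, by property (T) \cite{Wan}, and compactness would give $g,h$ which differ in $Q$ and satisfy $\norm{\psi_k(g)-\psi_k(h)}_2<1$ for all $k$. So there is an admissible sequence of irreducible representations $\alpha_k$ with dimensions $D_k\to\infty$. For large $k$, put
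\[
d_k=D_k-1-\Big\lceil\max_{d\leq D_k}f(d)\Big\rceil .
\]
Then $d_k/D_k\to1$ and $d_k+f(d_k)<D_k$. Compress $\alpha_k$ to $\C^{d_k}$ and take unitary polar parts. This gives an approximate homomorphism of $\Gamma$ that is close to $(\alpha_k)$. By (2), it is also close to an admissible sequence $(\beta_k)$ with dimensions $d_k\leq d_k'<D_k$. The normalized inclusion $\C^{d_k'}\to\C^{D_k}$ is an almost invariant unit vector of $\operatorname{Hom}(\beta_k,\alpha_k)$. By \eqref{eq:T} for $\Gamma_0$, there are intertwiners $T_k$ whose normalized distance to the inclusion tends to $0$. But $T_k=0$ by Schur's lemma, a contradiction.

For permutations, take transitive constituents $\alpha_k$, and restrict them to $d_k$ points by first return maps. The matrix of $T_k$ is a $\Gamma_0$-invariant function of $(x,y)\in\{1,\dots,d_k'\}\times\{1,\dots,D_k\}$. Consider the points $x$ for which exactly one $y$ has $|T_k(x,y)|>1/2$. They form an invariant set, which is non-empty for large $k$. On it, the map $x\mapsto y$ is equivariant, hence surjective by transitivity. This contradicts $d'_k<D_k$.
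\end{proof}

\section{Equivariant homomorphisms into abelian algebras}\label{sec:abelian}

In this section $R$ is a finitely generated ring, $V=R^4$ and $H=\St_4(R)$. Let $(A,\tau)$ be an abelian tracial von Neumann algebra with a trace-preserving right action $a\mapsto a^h$ of $H$. Let $\cE$ be the abelian group of homomorphisms $\rho:V\to\U(A)$ such that $\rho(v)^h=\rho(vh)$ for all $v,h$. Since
\begin{equation}\label{eq:determined}
\rho(re_j)=\rho(e_i)^{x_{ij}(r)}\rho(e_i)^*\qquad(i\neq j),
\end{equation}
we may identify $\rho$ with the tuple $(\rho(e_i))_i\in\U(A)^4$. We give $\U(A)^4$ the metric $\max_i\norm{u_i-u'_i}_2$.

The subgroup $Q_i=\langle x_{pq}(r):p\neq i\rangle$ of $H$ fixes $e_i$. It is a quotient of $R^3\rtimes\St_3(R)$, so it has property (T). Fix finite generating sets $S_i\subseteq Q_i$. For $u\in\U(A)^4$, let $\df(u)$ be the largest of the finitely many numbers
\[
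\norm{u_i^s-u_i}_2\quad(s\in S_i),\qquad\big\|u_i^{x_{ij}(1)}-u_iu_j\big\|_2\quad(i\neq j).
\]
Clearly $\df$ vanishes on $\cE$.

\begin{proposition}\label{prop:test}
There is a constant $C$, depending only on $R$ and the sets $S_i$, such that:
\begin{enumerate}
\item Every $u\in\U(A)^4$ lies within distance $C\df(u)$ of an element of $\cE$.
\item If $A^H=\C$, then distinct elements of $\cE$ are at distance more than $1/6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements involve only countably many elements of $A$. So we may assume that $A=L^\infty(\Omega,\mu)$ and $a^h(x)=a(hx)$, for a measure-preserving action on a standard probability space. Let $H$ act on the dual group $\widehat V$ by $(h\chi)(v)=\chi(vh)$. Every homomorphism $V\to\U(A)$ has the form $\rho_f(v)(x)=f(x)(v)$ for a Borel map $f:\Omega\to\widehat V$. It belongs to $\cE$ exactly when $f$ is equivariant. Moreover,
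\begin{equation}\label{eq:hamming}
2\mu(f\neq f')\leq\sup_{v\in V}\norm{\rho_f(v)-\rho_{f'}(v)}_2^2\leq4\mu(f\neq f'),
\end{equation}
where the first inequality follows by averaging over a F{\o}lner sequence of $V$.

(1) Let $\delta=\df(u)$. We write $a\approx b$ if $\norm{a-b}_2=O(\delta)$, with a constant depending only on $R$ and the $S_i$. In particular, the constant is independent of all ring elements and vectors appearing below.

\emph{Step 1: a uniform approximate homomorphism.}
By \eqref{eq:T}, $u_i$ is $O(\delta)$-close to its conditional expectation onto $A^{Q_i}$, and hence to a unitary of $A^{Q_i}$. So we may assume that $u_i$ is fixed by $Q_i$ and that $u_i^{x_{ij}(1)}\approx u_iu_j$. Put
\[
c_{ij}(r)=u_i^{x_{ij}(r)}u_i^*.
\]
If $p\notin\{i,j\}$, then the $p$-th row $\langle x_{pq}(s):q\neq p,\ s\in R\rangle$ lies in $Q_i$ and is normalized by $x_{ij}(r)$. Therefore
\begin{equation}\label{eq:c1}
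c_{ij}(r)^{x_{pq}(s)}=c_{ij}(r)\qquad(p\notin\{i,j\}).
\end{equation}
For distinct $l,i,j$, we have $x_{li}(a)x_{ij}(r)=x_{ij}(r)x_{lj}(ar)x_{li}(a)$. Applying both sides to $u_l$ and cancelling $u_l$ gives
\begin{equation}\label{eq:c2}
c_{li}(a)^{x_{ij}(r)}=c_{li}(a)\,c_{lj}(ar)^{x_{li}(a)}.
\end{equation}
Take $a=1$. Since $c_{li}(1)\approx u_i$, we get $c_{ij}(r)\approx c_{lj}(r)^{x_{li}(1)}$. The left side is fixed by $x_{li}(1)$, by \eqref{eq:c1}. Thus $c_{ij}(r)\approx c_{lj}(r)$.

For each $j$, choose some $i\neq j$ and put $c_j=c_{ij}$. We have just seen that the choice only matters up to $\approx$. So \eqref{eq:c1}, \eqref{eq:c2} and the identity $c_{ij}(r+s)=c_{ij}(r)^{x_{ij}(s)}c_{ij}(s)$ give, in turn,
\begin{gather*}
c_j(r)^{x_{pq}(s)}\approx c_j(r)\quad(p\neq j),\qquad c_i(a)^{x_{ij}(r)}\approx c_i(a)c_j(ar),\\
c_j(r+s)\approx c_j(r)c_j(s).
\end{gather*}
Hence $F(v)=\prod_jc_j(v_j)$ satisfies
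\begin{equation}\label{eq:F}
F(v+w)\approx F(v)F(w),\qquad F(v)^{x_{pq}(s)}\approx F(vx_{pq}(s)),\qquad F(e_j)\approx u_j.
\end{equation}

\emph{Step 2: an exact homomorphism.}
Using an invariant mean on $V$, let $\phi(v)\in A$ be the weak$^*$ average of $F(v+w)F(w)^*$ over $w$. By \eqref{eq:F},
\[
\phi(v)\approx F(v)\qquad\text{and}\qquad\norm{\phi(v)}_2\geq\operatorname{Re}\tau(\phi(v)F(v)^*)\geq1-O(\delta^2).
\]
The function $\phi$ is positive definite, because $\sum_{a,b}\bar\lambda_a\lambda_b\phi(v_b-v_a)$ is the average of $|\sum_b\lambda_bF(v_b+w)|^2$. Also $\phi(0)=1$. By Bochner's theorem, there is a measurable family of probability measures $\nu_x$ on $\widehat V$ with $\phi(v)(x)=\int\chi(v)\,d\nu_x(\chi)$. By Wiener's lemma, the F{\o}lner averages of $|\phi(v)(x)|^2$ converge to $m(x)=\sum_\chi\nu_x(\{\chi\})^2$. So $\int(1-m)\,d\mu=O(\delta^2)$.

Let $f(x)$ be the atom of $\nu_x$ of mass greater than $1/2$ if there is one, and the trivial character otherwise. In both cases $1-\nu_x(\{f(x)\})\leq2(1-m(x))$. Thus $|\rho_f(v)-\phi(v)|\leq4(1-m)$ pointwise, and $\rho_f(v)\approx F(v)$.

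\emph{Step 3: equivariance.}
By \eqref{eq:hamming} and \eqref{eq:F}, we have $\mu\{x:f(hx)\neq hf(x)\}=O(\delta^2)$ for every $h=x_{pq}(s)$. Let $Y\subseteq\Omega\times\widehat V$ be the union of the $H$-translates of the graph of $f$. Integrating the counting measures on the fibres against $\mu$ gives an $H$-invariant measure on $Y$. By \eqref{eq:T} for $H$, the indicator function of the graph is $O(\delta)$-close to an invariant vector $\xi\in L^2(Y)$.

If there is exactly one $\chi$ with $|\xi(x,\chi)|>1/2$, let $f_0(x)=\chi$. Otherwise let $f_0(x)$ be trivial. Then $f_0$ is equivariant. We have $f_0(x)=f(x)$ whenever $\xi$ and the indicator function are at distance less than $1/2$ in the fibre over $x$. So $\mu(f_0\neq f)=O(\delta^2)$, and $\rho_{f_0}(e_j)\approx u_j$.

(2) Let $\rho_f\in\cE$ be non-trivial. The set where $f$ is non-trivial is invariant, hence of full measure. By \eqref{eq:hamming} and \eqref{eq:determined},
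\[
\sqrt2\leq\sup_v\norm{\rho_f(v)-1}_2\leq8\max_i\norm{\rho_f(e_i)-1}_2.
\]
Since $\cE$ is a group and $\sqrt2/8>1/6$, the claim follows.
\end{proof}

\section{Flexible stability of Steinberg groups}\label{sec:main}

Throughout this section $R$ is a finitely presented ring, $n\geq8$ and $\Gamma=\St_n(R)$. Given a homomorphism $\pi$ into $\U(M)$, we write $a^h=\pi(h)^*a\pi(h)$. Let $R^\omega\supseteq R$ be the algebraic ultrapower of $R$. Our aim is to extend $\pi$ from $\Gamma$ to the Steinberg group of an ultraproduct of finite quotients of $R$.

\begin{definition}
A homomorphism $\rho:(R^\omega)^J\to\U(M)$ is \emph{internal} if there are ideals $I_k$ of finite index in $R$ and maps $F_k:(R/I_k)^J\to\U(d_k)$ such that $\rho((v_k))=(F_k(v_k))$ for every sequence $v_k\in R^J$. It is \emph{equivariant} if $\rho(v)^h=\rho(vh)$ for all $v\in(R^\omega)^J$ and all $h\in H_J\leq\Gamma$.
\end{definition}

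\subsection{Extending one row}

\begin{proposition}\label{prop:row}
Let $\pi:\Gamma\to\U(M)$ be a homomorphism, let $|J|=4$ and let $i\notin J$. Then $\pi\circ x_{iJ}$ extends to an internal equivariant homomorphism $(R^\omega)^J\to\U(M)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to an ergodic abelian algebra.}
Choose a set $L$ of three indices disjoint from $J\cup\{i\}$. Let
\[
K=\langle H_L,\ x_{il}(r),\ x_{lj}(r):l\in L,\ j\in J,\ r\in R\rangle.
\]
By the Steinberg relations, $x_{iJ}(R^J)$ is a central subgroup of $K$, and $H_J$ normalizes $K$. Every element of $K$ is a product of an element of $H_L$ and boundedly many elements $x_{il}(r)$, $x_{lj}(r)$ and $x_{ij}(r)=[x_{il}(r),x_{lj}(1)]$. So $K$ is a finite product of quotients of $R^3\rtimes\St_3(R)$. Hence $K$ and $\Lambda=KH_J$ have property (T).

Fix a finite generating set $S$ of $H_J$. For $\vphi:\Lambda\to\U(d)$, let $\Delta(\vphi)$ be the infimum of
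\begin{multline*}
\sup_{v,w}\norm{F(v+w)-F(v)F(w)}_2^2+\sum_{s\in S}\sup_v\norm{\vphi(s)^*F(v)\vphi(s)-F(vs)}_2^2\\
+\sum_{j\in J}\norm{F(e_j)-\vphi(x_{ij}(1))}_2^2
\end{multline*}
over all ideals $I$ of finite index and all maps $F:(R/I)^J\to\U(d)$. In view of \eqref{eq:determined}, the desired extension exists exactly when $\Delta(\vphi_k)\to0$ for maps $\vphi_k$ inducing $\pi|_\Lambda$. Taking direct sums and intersecting ideals shows that $\Delta$ is a cost. By Lemma~\ref{lem:reduction}, it suffices to construct the extension for an irreducible homomorphism $\pi:\Lambda\to\U(M)$, induced by maps $\vphi_k$.

By Theorem~\ref{thm:ALT}, $\pi(K)'\cap M=\prod_\omega B_k$. Averaging over $\U(B_k)$ shows that the centre of this algebra is $A=\prod_\omega A_k$, where $A_k$ is the centre of $B_k$. The algebra $A$ contains $\pi(x_{iJ}(R^J))$ and is normalized by $\pi(H_J)$. Also $A^{H_J}\subseteq\pi(\Lambda)'\cap M=\C$. We are therefore in the setting of Proposition~\ref{prop:test}, and $\sigma=\pi\circ x_{iJ}$ belongs to $\cE$.

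\emph{Step 2: $\cE$ is an ultraproduct of finite sets.}
Define $\df_k$ on $\U(A_k)^J$ by the same formula as $\df$, with $u^s$ interpreted as $\vphi_k(s)^*u\vphi_k(s)$. Then $\df((u_k))=\lim\df_k(u_k)$. Fix $\delta>0$ with $C\delta<1/100$, and consider the compact set $\Sigma_k=\{\df_k\leq\delta\}$. By Proposition~\ref{prop:test}(1), every sequence $u_k\in\Sigma_k$ represents a tuple within $1/100$ of an element of $\cE$. So by Proposition~\ref{prop:test}(2), for most $k$, any two points of $\Sigma_k$ are at distance less than $1/40$ or more than $1/8$. The first alternative is then an equivalence relation with finitely many classes, all compact. Choose a minimizer of $\df_k$ in each class, and let $\cE_k$ be the finite set of chosen points.

We claim that the natural map from the algebraic ultraproduct $\prod_\omega\cE_k$ to $\U(A)^J$ is a bijection onto $\cE$. It is injective since $\cE_k$ is $1/8$-separated. Given $u_k\in\cE_k$, take $\theta=(\theta_k)\in\cE$ within $1/100$ of $(u_k)$, where $\theta_k\in\U(A_k)^J$. For most $k$, the tuple $\theta_k$ lies in $\Sigma_k$, in the class of $u_k$. So $\df_k(u_k)\leq\df_k(\theta_k)\to0$, and $(u_k)\in\cE$. Conversely, given $\theta=(\theta_k)\in\cE$, let $u_k\in\cE_k$ represent the class of $\theta_k$. Then $(u_k)$ is an element of $\cE$ within $1/40$ of $\theta$, so it equals $\theta$.

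\emph{Step 3: the sets $\cE_k$ are $R$-modules.}
Left multiplication by $R$ on $R^J$ commutes with $H_J$. So the abelian group $\cE$ is a right $R$-module, via $(\theta\cdot r)(v)=\theta(rv)$. Fix a finite presentation of $R$ with generating set $T$. In terms of tuples, the group operations of $\cE$ are coordinatewise, and the action of $t\in T$ is given by \eqref{eq:determined}. These formulas make sense at level $k$, with values in $\U(d_k)^J$. Follow each of them by a nearest point map to $\cE_k$. By Step 2, this defines operations on $\cE_k$ whose ultraproducts are the operations of $\cE$.

A right $R$-module is an abelian group with endomorphisms indexed by $T$ that satisfy the defining relations of $R$. This is a \emph{finite} list of identities. By {\L}o\'s's theorem, $\cE_k$ is a right $R$-module for most $k$, and $\cE=\prod_\omega\cE_k$ as modules. The annihilator $I_k$ of $\cE_k$ is an ideal of finite index.

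Write $\sigma=(\sigma_k)$ with $\sigma_k\in\cE_k$. For $a=(a_k)\in R^\omega$, put $\sigma\cdot a=(\sigma_k\cdot a_k)\in\cE$. Define
\[
\rho(v)=\prod_{j\in J}(\sigma\cdot v_j)(e_j),\qquad v\in(R^\omega)^J.
\]
This is an internal homomorphism extending $\sigma$. For $\theta\in\cE$ and $r\in R$, the element $x_{pq}(r)\in H_J$ fixes $\theta(e_j)$ if $j\neq p$, and sends $\theta(e_p)$ to $\theta(e_p)\,(\theta\cdot r)(e_q)$. Taking $\theta=\sigma\cdot v_j$ gives $\rho(v)^{x_{pq}(r)}=\rho(v+v_pre_q)$. So $\rho$ is equivariant.
\end{proof}

The extension is unique, even on three coordinates. The proof is a variant of the spectral measure argument used for relative property (T) in \cite{Sh99}.

\begin{lemma}\label{lem:unique}
Let $\pi:\Gamma\to\U(M)$ be a homomorphism and let $|J|=3$. If two internal equivariant homomorphisms $\rho,\rho':(R^\omega)^J\to\U(M)$ agree on $R^J$, then they are equal.
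\end{lemma}

\begin{proof}
We may use the same ideals $I_k$ for both. Put $V_k=(R/I_k)^J$. The maps inducing $\rho$ and $\rho'$ are multiplicative up to a uniform error tending to $0$. By Theorem~\ref{thm:uniform}, after padding, we may take them to be representations
\[
\rho_k(v)=\sum_{\chi\in\widehat V_k}\chi(v)P_\chi,\qquad\rho'_k(v)=\sum_{\eta\in\widehat V_k}\eta(v)P'_\eta,
\]
where $P_\chi$ and $P'_\eta$ are the spectral projections. Let $(\vphi_k)$ induce $\pi$, and let $h\in H_J$. Equivariance holds uniformly in $v\in V_k$, so Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_\chi\norm{\vphi_k(h)^*P_\chi\vphi_k(h)-P_{h^{-1}\chi}}_2^2\to0,
\end{equation}
and likewise for $P'$.

Represent $R^J\rtimes H_J$ on $\ell^2(\widehat V_k\times\widehat V_k)$ by letting $H_J$ act diagonally and letting $v$ multiply by $\chi(v)\overline{\eta(v)}$. Consider the unit vector $\xi_k(\chi,\eta)=\|P_\chi P'_\eta\|_2$. For any projections $p_l$ with sum $1$, we have $\sum_l\norm{xp_l}_2^2=\sum_l\norm{p_lx}_2^2=\norm x_2^2$. So by the triangle inequality, $\norm{h\xi_k-\xi_k}$ is at most the sum of the square roots of \eqref{eq:parseval} and of its analogue for $P'$. Thus it tends to $0$. The matrices $P_\chi P'_\eta$ are pairwise orthogonal in $L^2$, so
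\[
\norm{v\xi_k-\xi_k}^2=\sum_{\chi,\eta}|\chi(v)-\eta(v)|^2\|P_\chi P'_\eta\|_2^2=\norm{\rho_k(v)-\rho'_k(v)}_2^2.
\]
This tends to $0$ for each fixed $v\in R^J$. Since $R^J\rtimes H_J$ has property (T), it tends to $0$ uniformly in $v$. That is, $\rho=\rho'$.
\end{proof}

\subsection{The Steinberg relations}

\begin{proposition}\label{prop:steinberg}
Let $\pi:\Gamma\to\U(M)$ be a homomorphism. There are finite quotients $R_k$ of $R$, with algebraic ultraproduct $\bR$, and a homomorphism $\Pi:\St_n(\bR)\to\U(M)$ such that:
\begin{enumerate}
\item $\pi$ is the composition of $\Gamma\to\St_n(\bR)$ with $\Pi$;
\item each map $a\mapsto\Pi(x_{ij}(a))$ is induced by maps $X_{ij,k}:R_k\to\U(d_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $|J|=4$ and $i\notin J$, let $\rho_{iJ}$ be given by Proposition~\ref{prop:row}. By Lemma~\ref{lem:unique}, $\rho_{iJ}$ and $\rho_{iJ'}$ agree on the coordinates in $J\cap J'$ when $|J\cap J'|=3$. Exchanging one index at a time, we see that
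\[
X_{ij}(a)=\rho_{iJ}(ae_j),\qquad a\in R^\omega,
\]
does not depend on the choice of $J\ni j$. We also write $\rho_{iJ}(v)=\prod_{j\in J}X_{ij}(v_j)$ when $|J|=3$. Intersecting the finitely many ideals involved at each level $k$, we obtain rings $R_k$ as in (2). It remains to check the Steinberg relations.

Relation \eqref{St1} is clear, and so is \eqref{St2} when $p=i$. Together with equivariance, this gives \eqref{St2} and \eqref{St3} whenever \emph{the second argument lies in $R$}. Now let $a,b\in R^\omega$.

For \eqref{St2}, suppose first that $q\neq j$. Choose a set $J\ni q$ of three indices disjoint from $\{i,j,p\}$. We already know that $X_{ij}(a)$ commutes with $\pi(H_J)$ and with $\rho_{pJ}(R^J)$. So the conjugate of $\rho_{pJ}$ by $X_{ij}(a)$ is internal, equivariant, and equal to $\rho_{pJ}$ on $R^J$. By Lemma~\ref{lem:unique}, $X_{ij}(a)$ commutes with $X_{pq}(b)$. If $q=j$, choose $l\notin\{i,j,p\}$. Then $X_{pj}(b)=[X_{pl}(b),X_{lj}(1)]$, and $X_{ij}(a)$ commutes with both entries.

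For \eqref{St3}, choose a set $J\ni l$ of three indices disjoint from $\{i,j\}$. Consider
\[
v\mapsto X_{ij}(a)\rho_{jJ}(v)X_{ij}(a)^{-1}\qquad\text{and}\qquad v\mapsto\rho_{iJ}(av)\rho_{jJ}(v).
\]
By \eqref{St2}, both are internal equivariant homomorphisms. They agree on $R^J$ by the case of \eqref{St3} that we already know. By Lemma~\ref{lem:unique} they agree at $v=be_l$, as required.
\end{proof}

\subsection{Flexible HS-stability}
A \emph{congruence representation} of $\Gamma$ is a finite-dimensional unitary representation with finite image that factors through $\St_n(R/I)$ for an ideal $I$ of finite index.

\begin{theorem}\label{thm:HS}
After padding, every homomorphism $\pi:\Gamma\to\U(M)$ is induced by congruence representations. Every approximate homomorphism $\Gamma\to\U(d_k)$ is flexibly close to a sequence of congruence representations.
\end{theorem}

\begin{proof}
Fix a finite generating set $S$ of $\Gamma$. For $\vphi:\Gamma\to\U(d)$, let $\Delta(\vphi)$ be the infimum of
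\[
\frac{d'-d}{d}+\sum_{s\in S}\norm{\vphi(s)-P\psi(s)P}_2^2
\]
over congruence representations $\psi$ of dimension $d'\geq d$. This is a cost. The first assertion says that $\Delta(\pi)=0$, and it implies the second because $\omega$ is arbitrary. By Lemma~\ref{lem:reduction}, we may assume that $\pi$ is irreducible. Take $R_k$, $\bR$ and $\Pi$ from Proposition~\ref{prop:steinberg}. By Theorem~\ref{thm:K}(2), the group $\Pi(K_2(n,\bR))$ commutes with $\pi(\Gamma)$, so it consists of scalars.

The finite groups $G_k=\EL_n(R_k)$ are perfect and generated by $|S|$ elements. By Theorem~\ref{thm:K}(2) and (3), their algebraic ultraproduct is contained in $[\GL_n(\bR),\GL_n(\bR)]=\EL_n(\bR)$. Applying this to elements of maximal length, we find $N$ such that, for most $k$, every $g\in G_k$ is a product of at most $N$ elementary matrices. Choose such a product for each $g$, and let $\Phi_k(g)$ be the corresponding product of values of the maps $X_{ij,k}$. For any sequence $g_k\in G_k$, the unitary $(\Phi_k(g_k))$ is the image under $\Pi$ of a lift of $(g_k)$ to $\St_n(\bR)$. Hence there are $c_k(g,h)\in\T$ with
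\begin{equation}\label{eq:projective}
\max_{g,h\in G_k}\norm{\Phi_k(g)\Phi_k(h)-c_k(g,h)\Phi_k(gh)}_2\to0.
\end{equation}
Moreover, if $\gamma_k\in G_k$ denotes the image of $\gamma\in\Gamma$, then
\begin{equation}\label{eq:scalar}
(\Phi_k(\gamma_k))\in\T\,\pi(\gamma).
\end{equation}

We correct $c_k$ to a cocycle by averaging, as in \cite{Kaz}. By \eqref{eq:projective} and associativity, its coboundary is $\exp(\mathrm i\beta_k)$ for a real cochain $\beta_k$ with $\norm{\beta_k}_\infty\to0$. The coboundary of $\beta_k$ is small and takes values in $2\pi\Z$, so it vanishes for most $k$. Averaging $\beta_k$ over one variable exhibits it as the coboundary of a real cochain $\alpha_k$ with $\norm{\alpha_k}_\infty\leq\norm{\beta_k}_\infty$. Replacing $c_k$ by $c_k\exp(-\mathrm i\alpha_k)$, we may assume that $c_k$ is a $2$-cocycle. Its $|G_k|$-th power is a coboundary. So after multiplying each $\Phi_k(g)$ by a scalar, we may also assume that $c_k$ takes values in a finite subgroup $Z_k\leq\T$. Both \eqref{eq:projective} and \eqref{eq:scalar} still hold.

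Let $\widetilde G_k$ be the central extension of $G_k$ by $Z_k$ defined by $c_k$. It is finite, and $(z,g)\mapsto z\Phi_k(g)$ is multiplicative on it up to a uniform error tending to $0$. By Theorem~\ref{thm:uniform}, after padding, this map is uniformly $o(1)$-close to a representation $\Psi_k$ of $\widetilde G_k$. By Theorem~\ref{thm:K}(1), the map $\St_n(R_k)\to G_k$ lifts to $\widetilde G_k$. Composing with $\Psi_k$ gives congruence representations $\psi_k$ of $\Gamma$. By \eqref{eq:scalar}, we have $(\psi_k(\gamma))=\lambda(\gamma)\pi(\gamma)$ for scalars $\lambda(\gamma)\in\T$. Then $\lambda$ is a homomorphism, and it is trivial because $\Gamma$ is perfect.
\end{proof}

\subsection{From HS-stability to P-stability}
For certain amenable groups, P-stability implies HS-stability \cite[Proposition~F]{FGS}. Property (T) gives an implication in the other direction.

\begin{proposition}\label{prop:HStoP}
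Let $\Lambda$ have property (T), and let $\vphi_k:\Lambda\to\Sym(d_k)$ be an approximate homomorphism. If it is flexibly close to a sequence of unitary representations $\psi_k$ with finite image, then it is flexibly close to a sequence of homomorphisms into symmetric groups.
\end{proposition}

\begin{proof}
Adding fixed points, we may assume that $\vphi_k$ and $\psi_k$ have the same dimension $d=d_k$. Give the space of linear maps $T:\C^d\to\C^d\otimes\C^d$ the norm $(\Tr(T^*T)/d)^{1/2}$. The group $\U(d)$ acts unitarily on it by $u\cdot T=(u\otimes u)Tu^*$. Permutation matrices fix the unit vector $W:e_x\mapsto e_x\otimes e_x$. For $a\in\bM_d$, each of $(a\otimes1)W$, $(1\otimes a)W$ and $Wa$ has norm $\norm a_2$. Hence $\norm{u\cdot W-u'\cdot W}\leq3\norm{u-u'}_2$. So $W$ is almost invariant under $\psi_k$, and \eqref{eq:T} gives
\[
\eps_k=\sup_{g\in\Lambda}\norm{\psi_k(g)\cdot W-W}\to0.
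\]
For $u\in\psi_k(\Lambda)$, expanding the square yields
\[
\frac2d\sum_{x,y}|u_{yx}|^2(1-\operatorname{Re}u_{yx})=\norm{(u\otimes u)W-Wu}^2\leq\eps_k^2.
\]
Let $y(x)$ maximize $\operatorname{Re}u_{yx}$. Since $\sum_y|u_{yx}|^2=1$, we get $\frac1d\sum_x\norm{ue_x-e_{y(x)}}^2\leq\eps_k^2$. The map $x\mapsto y(x)$ is injective on the set where $\norm{ue_x-e_{y(x)}}^2<1/2$, and this set omits at most $2\eps_k^2d$ points. Extend the injection to a permutation $F(u)$. Then $\norm{F(u)-u}_2\leq3\eps_k$. Now apply Theorem~\ref{thm:uniform}(2) to the map $F$ on the finite group $\psi_k(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Part (2) follows from Theorem~\ref{thm:HS} and Proposition~\ref{prop:HStoP}. For (1), recall that $\SL_n(\Z)=\St_n(\Z)/\langle z\rangle$ for a central element $z$ of order two \cite[Theorem~10.1]{Mil}. By (2), an approximate homomorphism of $\SL_n(\Z)$ is flexibly close to homomorphisms $\psi_k$ of $\St_n(\Z)$, and then $\norm{\psi_k(z)-1}_2\to0$. The fixed subspace (or fixed point set) of $\psi_k(z)$ is invariant, and its relative size tends to $1$. Replace $\psi_k$ by the trivial action on its complement.
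\end{proof}

\section{Local stability and approximation properties}\label{sec:local}

\subsection{Direct limits}
The following is a variant of \cite[Proposition~3.16]{FGS}. It holds for both unitaries and permutations.

\begin{lemma}\label{lem:limit}
Let $\Gamma$ be the direct limit of countable groups $\Gamma_1\to\Gamma_2\to\cdots$, and let $\vphi$ be an approximate homomorphism of $\Gamma$. Suppose that its pullback to each $\Gamma_m$ is flexibly close to a sequence of homomorphisms. Then $\vphi$ is flexibly close to a partial homomorphism. If no added dimensions are needed in the hypothesis, then none are needed in the conclusion.
\end{lemma}

\begin{proof}
Let $B\subseteq\Gamma$ be finite. For large $m$, we can lift the elements of $B\cup B^2$ to $\Gamma_m$ so that $\tilde g\tilde h=\widetilde{gh}$ for all $g,h\in B$. Compose these lifts with the given homomorphisms, and extend arbitrarily to $\Gamma$. The resulting maps are multiplicative on $B$, and their distance to $\vphi_k$ on $B$ tends to $0$. Now let $B$ exhaust $\Gamma$ sufficiently slowly as $k\to\infty$.
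\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
A countable ring $R$ is the direct limit of a sequence of finitely presented rings $R_m$, and $\St_n(R)$ is the direct limit of the groups $\St_n(R_m)$. Apply part (2) and Lemma~\ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infty}]
The group in question is the direct limit of the groups $\Gamma_m=\SL_m(\Z)$, respectively $\Gamma_m=\St_m(R_m)$, for $m\geq3$. Fix $m$ and an approximate homomorphism $\vphi$ of dimensions $d_k$. By Theorem~\ref{thm:main}, its pullback to $\SL_{3m}(\Z)$, respectively $\St_{3m}(R_m)$, is flexibly close to homomorphisms $\psi_k$ of dimensions $d_k'$. The three diagonal blocks give commuting conjugate subgroups $L_1,L_2,L_3$ of the image of $\psi_k$, where $L_1$ is the image of $\Gamma_m$. By Lemma~\ref{lem:limit}, it suffices to remove the added dimensions after restricting to $\Gamma_m$. We need only consider those $k$ with $d_k'>d_k$, and along them $d_k\to\infty$.

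We claim that, for every $\eps>0$ and large $k$, the irreducible constituents (or orbits) of $L_1$ of size less than $\eps d_k'$ have total size at least $d_k'/3$. In the unitary case, every irreducible constituent of $L_1\times L_2$ is a tensor product with a factor of dimension at most $\sqrt{d_k'}$. The claim follows since $L_1$ and $L_2$ are conjugate.

In the permutation case, it suffices by conjugacy to show that no point has all three $L_j$-orbits of size at least $\eps d_k'$. Suppose that some point does, and let $Y$ be its orbit under $L_1L_2L_3$. Then $L_1$ and $L_2$ each have at most $1/\eps$ orbits on $Y$. The subgroup $L\leq L_3$ preserving each of these orbits has index bounded in terms of $\eps$. For $g,g'\in L$ and $y\in Y$, write $gy=h_1y$ and $g'y=h_2y$ with $h_j\in L_j$. Then $gg'y=h_2h_1y=h_1h_2y=g'gy$. So $L$ acts on $Y$ through its abelianization. By property (T), $\Gamma_m$ has finitely many subgroups of each finite index, all with finite abelianization. Hence the $L_3$-orbits in $Y$ have size bounded in terms of $\eps$ and $m$. This is impossible for large $k$.

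Delete small constituents until at least $d'_k-d_k$ dimensions are gone, and add trivial ones to return to dimension $d_k$. Letting $\eps\to0$ slowly, this affects only $o(d_k)$ dimensions. The part that remains can be moved into the first $d_k$ coordinates by a unitary (or permutation) $u$ with $u-1$ of rank $o(d_k)$. We obtain homomorphisms of $\Gamma_m$ of dimension $d_k$ that are close to the pullback of $\vphi$.
\end{proof}

\subsection{Hyperlinear quotients}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) If $R$ is LEF, it embeds in an ultraproduct of finite rings. Then $\EL_n(R)$ is LEF, hence sofic, hence hyperlinear.

Conversely, suppose that $\EL_n(R)\leq\U(M)$, and let $B\subseteq R$ be a finite set containing $1$. Let $R_0$ be the ring with generators $[b]$, $b\in B$, and relations $[1]=1$, $[a]+[b]=[a+b]$ and $[a][b]=[ab]$, whenever these make sense. Apply Theorem~\ref{thm:HS} to $\pi:\St_n(R_0)\to\EL_n(R)\leq\U(M)$. Thus $\pi$ is induced by representations of $\St_n(R_0/I_k)$, with $R_0/I_k$ finite. For distinct $a,b\in B$ we have $\pi(x_{12}([a]-[b]))\neq1$, so $[a]-[b]\notin I_k$ for most $k$. Hence $B\to R_0/I_k$ is the required injection.

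(2) Let $G=A_5\wr\Z$, which is finitely generated and LEF but not residually finite \cite{VG,Gru}. The ring $R=\bF_2[G]$ is finitely generated and LEF. Let $\Gamma$ be the largest hyperlinear quotient of $\St_n(R)$. It has property (T), and it maps onto $\EL_n(R)$.

A partial homomorphism of $\St_n(R)$ induces, along each ultrafilter, a homomorphism into an algebraic ultraproduct of unitary groups. The image is LEF \cite[Lemma~2.13]{FGS}, so this homomorphism factors through $\Gamma$. Hence partial homomorphisms of $\St_n(R)$ descend to $\Gamma$. By Theorem~\ref{thm:main}(3), $\Gamma$ is flexibly locally stable in both senses. It is then LEF by \cite[Lemma~3.12]{FGS}.

Let $g\in G\setminus\{1\}$ die in all finite quotients of $G$. In a finite quotient of $\St_n(R)$, the set of $r$ for which $x_{12}(r)$ dies is an ideal of finite index, by \eqref{St1} and \eqref{St3}. It therefore contains $g-1$. But $x_{12}(g-1)$ survives in $\EL_n(R)$. So $\Gamma$ is not residually finite. Being finitely generated and sofic, it is not flexibly stable in either sense (see \cite{BL} and \cite[\S3.3]{FGS}).

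(3) By stability for $K_2$ \cite{vdK}, the kernel of $\St_n(\Z[1/p])\to\SL_n(\Z[1/p])$ is central and isomorphic to $K_2(\Z[1/p])$. By the localization sequence \cite[Chapter~V, \S6]{Wei}, this group is an extension of $\bF_p^\times$ by $K_2(\Z)=\Z/2\Z$. As $p\geq5$, it contains an element $z$ with $z^2\neq1$. The finite quotients of $\Z[1/p]$ are rings $\Z/N\Z$, and $K_2(n,\Z/N\Z)$ has order at most two by \cite[\S10]{Mil} and Theorem~\ref{thm:K}(2). So $z^2$ dies in every congruence representation. By Theorem~\ref{thm:HS}, it dies under every homomorphism into $\U(M)$.
\end{proof}

\end{document}
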